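\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pos}{\overline{\mathcal C}_X}
\newcommand{\Mov}{\overline{\operatorname{Mov}}(X)}
\newcommand{\Bp}{\mathbf B_+}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
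\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Birationality of big and nef linear systems]{Birationality of big and nef linear systems on irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Saint-Donat's birationality criterion from K3 surfaces to irreducible symplectic varieties of any dimension and deformation type. If the square of a big and nef line bundle $L$ exceeds a bound which is polynomial in the dimension, then $|L|$ is birational unless it fails to be so on the fibres of a rational Lagrangian fibration. In particular, $|3L|$ is birational. For the four known deformation types the criterion is purely numerical.
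\end{abstract}

\maketitle

\section*{Introduction}

Irreducible symplectic varieties are one of the three building blocks of projective manifolds with vanishing first Chern class. In dimension two they are the K3 surfaces, whose linear systems are completely understood. Much less is known about linear systems in higher dimension.

This article asks when a big and nef line bundle $L$ on such a variety is \emph{birational}, by which we mean that $|L|$ maps the variety birationally onto its image. For surfaces the answer is classical.

\begin{proposition*}[{\cite{May,SD}}]
Let $L$ be a nef line bundle on a K3 surface with $L^2\geq 10$. Then $L$ is birational if and only if there is no elliptic curve $E$ with $L\cdot E\in\{1,2\}$.
\end{proposition*}

Thus $3L$ is always birational, as it is on abelian varieties by the theorem of Lefschetz.

In dimension $2n$, Rie\ss{} \cite{Rie} and Agostini--H\"oring \cite{AH} have extended the description of fixed divisors. For birationality, Kapustka--Mongardi--Pacienza--Pokora \cite{KMPP} obtain effective bounds from the theory of adjoint systems. The multiples of $L$ required by that theory grow with $n$, and this remains so after the recent work on Fujita's freeness conjecture \cite{Han,OA3}. Smaller multiples are known to suffice for general members of many polarized families of K3$^{[n]}$-type and Kum$^n$-type (see \cite{Deb,Pil}).

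Our main result applies to every member of every deformation type, and it concerns $L$ itself. Write $q$ for the Beauville--Bogomolov--Fujiki form.

\begin{theorem*}[see Theorem \ref{thm:main} and Corollary \ref{cor:criterion}]
Let $X$ be an irreducible symplectic variety of dimension $2n$ and Picard number $\rho$. Let $L$ be a big and nef line bundle with
\[
q(L)>C(\rho)\,n^{10},
\]
where $C(\rho)$ is an effectively computable constant. Then $L$ is birational if and only if its restriction to the general fibre of every rational Lagrangian fibration of $X$ is birational.
\end{theorem*}

For $n\geq10$ one has $\rho\leq21$ by \cite[Theorem 1.1]{FWZ}, so the constant is then absolute.

\begin{corollary*}[see Corollary \ref{cor:3L}]
Under the same assumptions, $|2L|$ defines a generically finite map and $3L$ is birational.
\end{corollary*}

The number $3$ is optimal in every dimension. For the known deformation types we obtain a criterion of exactly Saint-Donat's shape.

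\begin{theorem*}[see Propositions \ref{prop:K3} and \ref{prop:Kum}]
There is an absolute constant $C$ with the following property. Let $L$ be big and nef with $q(L)>Cn^{10}$.
\begin{enumerate}
\item For K3$^{[n]}$-type and OG10-type, $L$ is birational if and only if there is no $f\in\Pic(X)$ with $q(f)=0$ and $(L,f)\in\{1,2\}$.
\item For Kum$^n$-type and OG6-type, $L$ is birational if and only if there is no $f\in\Pic(X)$ with $q(f)=0$ and $(L,f)=1$.
\end{enumerate}
\end{theorem*}

Behind these results lies a dichotomy for the Seshadri constant of $L$ at a very general point. Either it is at least $\sqrt{q(L)}/n^4$, up to a factor depending on $\rho$, or it equals the Seshadri constant of a Lagrangian fibre.

The link between small Seshadri constants and fibrations goes back to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}, and rests on the differentiation lemma of Ein--K\"uchle--Lazarsfeld \cite{EKL}. We apply that lemma to a section on $X\times X$ which vanishes along the diagonal, as is also done by Xu \cite[Section 12]{Xu}. Bogomolov's instability method \cite{Bog} then gives a pseudo-effective integral class of small degree. An argument with Cartan matrices ensures that this class can be taken in the closed positive cone. If it is isotropic, we extend sections from the fibres of the associated fibration by differentiating along Hamiltonian vector fields. For unknown deformation types, the existence of this fibration relies on the recent results collected in Theorem \ref{thm:SYZ}.

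As for K3 surfaces, some lower bound on $q(L)$ is needed for the criterion. We prove nothing about birationality below our bound, and we do not treat very ampleness.

\medskip

Sections \ref{sec:basic} to \ref{sec:Lag} contain the tools. The main theorem is stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}, and its hypotheses are discussed in Section \ref{sec:discussion}. Sections \ref{sec:K3} and \ref{sec:Kum} deal with the known deformation types.

\section{Preliminaries on irreducible symplectic varieties}\label{sec:basic}

Throughout, $X$ is a complex \emph{irreducible symplectic variety}: it is smooth, projective and simply connected, and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form. Its dimension is $2n$ and its Picard number is $\rho$. We write $a\lesssim b$ if $a\leq cb$ for an effectively computable constant $c>0$ depending only on $\rho$.

The form $q$ on $H^2(X,\bZ)$ is integral and primitive, and $(\ ,\ )$ denotes its bilinear form. It has signature $(1,\rho-1)$ on $\Pic(X)$. Fujiki's relation reads $\int_X\alpha^{2n}=c_Xq(\alpha)^n$. The greatest common divisor of the values of $q$ divides $2$, so $2^nc_X$ is a positive integer. Hence every ample class $H$ satisfies
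\begin{equation}\label{eq:tau}
\tau(H):=(H^{2n})^{1/2n}\geq\sqrt{q(H)/2}.
\end{equation}

A \emph{model} of $X$ is an irreducible symplectic variety with a birational map to $X$. Such a map is an isomorphism in codimension one and preserves $q$. We use it to identify line bundles and their sections. Let $\Pos$ and $\Mov$ be the closures of the positive cone and of the movable cone in $\Pic(X)_\bR$. A prime divisor $D$ is \emph{exceptional} if $q(D)<0$.

\begin{proposition}[{\cite{Huy99,Huy03,Bou,Mar}; for (3) see also \cite[Proposition 2.7]{Rie}}]\label{prop:facts}
\leavevmode
\begin{enumerate}
\item Classes in the interior of $\Pos$ are big. Distinct prime divisors pair non-negatively.
\item $\Mov$ consists of the classes in $\Pos$ which pair non-negatively with all prime exceptional divisors. These classes pair non-negatively with all pseudo-effective classes.
\item The union of the ample cones of the models is dense in $\Mov$. An integral class of positive square in $\Mov$ is big and nef on some model.
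\item A pseudo-effective class $T$ has a Zariski decomposition $T=P+\sum a_iD_i$. Here $P\in\Mov$, $a_i>0$, and the $D_i$ are prime divisors orthogonal to $P$ with negative definite Gram matrix. Every effective divisor of class $T$ contains $\sum a_iD_i$.
\item If $D$ is prime exceptional, then $2(D,\alpha)/q(D)\in\bZ$ for all $\alpha\in H^2(X,\bZ)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:cone}
Let $h,M\in\Pos$ with $q(h)>0$ and $M\neq0$. Then $h-\frac{q(h)}{2(h,M)}M\in\Pos$.
\end{lemma}
\begin{proof}
The square of this class is a positive multiple of $q(M)$, and its pairing with $h$ is $q(h)/2$.
\end{proof}

\begin{definition}
A \emph{rational Lagrangian fibration} of $X$ is a Lagrangian fibration $\pi\colon X'\to\bP^n$ with connected fibres on a model $X'$. Its \emph{class} is $f=\pi^*\cO(1)$. Restrictions of line bundles to its fibres are taken on $X'$.
\end{definition}

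\begin{theorem}\label{thm:SYZ}
Every integral class $0\neq M\in\Mov$ with $q(M)=0$ is a positive integer multiple of the class of a rational Lagrangian fibration.
\end{theorem}
\begin{proof}
This combines known results. A non-trivial nef isotropic line bundle on a compact irreducible hyperk\"ahler manifold is semiample and defines a Lagrangian fibration (\cite[Theorem 1.2]{EM}, \cite{OA1}). The base is $\bP^n$ (\cite{OA2}, see also \cite{Liu}), and the pullback of $\cO(1)$ is primitive (\cite{KV}, see also \cite{KOS}).

It remains to find a model on which $M$ is nef. For $b_2(X)\neq4$ this is \cite[Proposition 2.7]{Rie}. In any case, $M$ is nef on a very general small deformation of $(X,M)$, whose Picard group has rank one. So a multiple of $M$ is effective there, and hence on $X$ by semicontinuity. The model then exists by termination of flops \cite{MZ}.
\end{proof}

For a big line bundle $D$, let $s(D)$ be the largest order of jets which $|D|$ separates at a general point, and put
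\[
\eps(D):=\limsup_{m\to\infty}\frac{s(mD)}{m}.
\]
This number does not depend on the model. It is homogeneous, it extends continuously to the big cone, and $\eps(D)\geq\eps(D')$ if $D-D'$ is pseudo-effective. For big and nef $D$ it is the Seshadri constant $\inf_{C\ni x}(D\cdot C)/\mult_xC$ at a very general point $x$ (see \cite[Section 6]{ELMNP}).

\begin{proposition}[{\cite{EKL}, \cite[Proposition 5.1.19]{Laz}}]\label{prop:EKL}
A big and nef line bundle $L$ on $X$ satisfies $\eps(L)\geq\frac1{2n}$. If $\eps(L)>4n$, then $L$ is birational.
\end{proposition}

\section{Prime exceptional divisors}\label{sec:walls}

In this section we move a given class away from all walls of the movable cone. The only obstruction is an integral class of small degree in $\Pos$. Such a class can be made movable by reflections.

\begin{lemma}[{\cite[Proposition 3.4 and proof of Lemma 5.1]{Rie}}]\label{lem:reflect}
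Every integral class $0\neq M\in\Pos$ is the sum of an effective divisor and an integral class $0\neq M'\in\Mov$.
\end{lemma}

Let $D_1,\dots,D_r$ be prime divisors with negative definite Gram matrix, so that $r<\rho$. Their \emph{Cartan matrix} has the entries $2(D_i,D_j)/q(D_j)$. By Proposition \ref{prop:facts}(1) and (5) and by definiteness, the off-diagonal entries lie in $\{0,-1,-2,-3\}$. Hence only finitely many matrices occur for given $\rho$. Their inverses have non-negative entries, as does the inverse of any positive definite symmetric matrix with non-positive off-diagonal entries. Fix a number $\kappa\geq1$, depending only on $\rho$, which bounds the determinant of each such Cartan matrix and the sum of the entries of its inverse.

\begin{lemma}\label{lem:denominator}
Let $T=P+\sum a_iD_i$ be the Zariski decomposition of a pseudo-effective integral class. There is a positive integer $k\leq\kappa$ such that $kP$ and all $ka_i$ are integral.
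\end{lemma}
\begin{proof}
For each $j$, the number $\sum_i a_i\cdot2(D_i,D_j)/q(D_j)=2(T,D_j)/q(D_j)$ is an integer. Take for $k$ the determinant of the Cartan matrix.
\end{proof}

\begin{proposition}\label{prop:walls}
Let $h\in\Mov$ with $q(h)=1$, and let $R\geq1$. At least one of the following holds.
\begin{enumerate}
\item There is $h'\in\Mov$ with $q(h')=1$ and $(h,h')\lesssim R^2$, such that $(D,h')\geq R$ for every prime exceptional divisor $D$.
\item There is an integral class $0\neq M\in\Pos$ with $(M,h)\lesssim R^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R_1=(3\kappa+1)R$, and let $\cS$ be the set of prime exceptional divisors $D$ with $(D,h)\leq R_1$.

Suppose that some subset of $\cS$ with at most $\rho$ elements has a Gram matrix which is not negative definite. Let $T$ be the sum of its members. The positive part $P$ of $T$ is non-zero, since otherwise $T$ would coincide, as a divisor, with its negative part. Moreover $(P,h)\leq(T,h)\leq\rho R_1$. So (2) holds by Lemma \ref{lem:denominator}.

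We may therefore assume that $\cS=\{D_1,\dots,D_r\}$ has negative definite Gram matrix. On its span we use the norm $|v|=\sqrt{-q(v)}$. Define $E=\sum e_iD_i$ by the conditions $(E,D_j)=-1$. The Cartan matrix sends the vector with entries $y_i=e_i|q(D_i)|/2$ to $(1,\dots,1)$. Hence
\[
y_i\geq0,\qquad \sum y_i\leq\kappa,\qquad |E|^2=\sum e_i\leq2\kappa.
\]
Write $h=h_0-Y$, with $Y$ in the span of $\cS$ and $h_0$ orthogonal to it. Then $q(h_0)=1+|Y|^2$. Since $(Y,D_j)\leq0$ for all $j$, the coefficients of $Y$ are non-negative. In particular $(Y,E)\leq0$, so $Z=Y+RE$ satisfies $|Z|\geq|Y|$. Set
\[
\beta=\sqrt{\frac{1+|Z|^2}{1+|Y|^2}}\geq1,\qquad
h'=\beta h_0-Z=\beta h+(\beta-1)Y-RE.
\]
Then $q(h')=1$ and
\[
0<(h,h')=\sqrt{(1+|Y|^2)(1+|Z|^2)}+(Y,Z)\leq1+\tfrac12|Z-Y|^2\leq1+\kappa R^2.
\]
For the members of $\cS$ we have $(D_j,h')=(D_j,h)+R\in[R,R_1+R]$.

If $(D,h')\geq R$ also holds for all prime exceptional $D\notin\cS$, then $h'\in\Mov$ and (1) is proved. Otherwise pick such a $D$ with $(D,h')<R$, and consider the integers $m_i=2(D,D_i)/|q(D_i)|\geq0$. As $(D,Y)\geq0$, we get
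\[
R>(D,h')\geq R_1-R\,(D,E)=R_1-R\sum y_im_i.
\]
Thus $m_i\geq4$ for some $i$. With $p=(D,D_i)>0$ this says $q(D_i)\geq-p/2$. Proposition \ref{prop:facts}(5) gives $q(D)\geq-2p$. The effective class $M=D+2D_i$ therefore satisfies
\[
q(M)=q(D)+4p+4q(D_i)\geq0,\qquad (M,h')\leq3R+2R_1.
\]
So $M\in\Pos$. By Lemma \ref{lem:cone} we have $2(h,h')h'-h\in\Pos$, whence $(M,h)\leq2(h,h')(M,h')\lesssim R^3$.
\end{proof}

\section{Seshadri constants and the cotangent bundle}\label{sec:cotangent}

In this section a small Seshadri constant is shown to produce a subsheaf of $\Omega_X$ of almost zero degree. For Steps 1 and 2 below compare \cite[Section 12]{Xu}.

We need the following form of the theory of optimal destabilizing flags.

\begin{theorem}[{\cite[Theorem 4.2]{Kem}, \cite[Proposition 1.12]{RR}}]\label{thm:Kempf}
Let $V$ be a finite-dimensional vector space over a field $K$ of characteristic zero. Let $0\neq Q\in\Sym^jV$ be unstable for $\mathrm{SL}(V)$. There are a flag $0=V_0\subsetneq\dots\subsetneq V_r=V$ defined over $K$, with quotients $G_i=V_i/V_{i-1}$, and rational numbers $\lambda_1>\dots>\lambda_r$ with $\sum\lambda_i\dim G_i=j$, such that the following holds.

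Give $G_i$ the weight $\lambda_i$, and put $\nu=\sum\lambda_i^2\dim G_i$. Then $Q$ lies in the part of $\Sym^jV$ of weight at least $\nu$. Its component $Q_0\in\Sym^j(\bigoplus G_i)_\nu$ of weight $\nu$ satisfies $F(Q_0)\neq0$ for some $\prod\mathrm{GL}(G_i)$-equivariant polynomial map
\[
F\colon\Sym^j\Bigl(\bigoplus G_i\Bigr)_\nu\longrightarrow\bigotimes(\det G_i)^{\otimes p\lambda_i},
\]
homogeneous of some degree $p>0$.
\end{theorem}

\begin{proposition}\label{prop:instability}
Let $H$ be an ample $\bQ$-divisor on $X$ with $\eps(H)<\tau(H)/(12n)$. Then there is a pseudo-effective integral class $T\neq0$ with
\[
(T,H)\leq24n\,\frac{q(H)}{\tau(H)}.
\]
\end{proposition}

\begin{proof}
Put $d=2n$. The bundle $\Omega_X$ is stable of degree zero for every polarization, by Yau's theorem and the irreducibility of the holonomy representation. The statement is invariant under scaling $H$. By Flenner's restriction theorem \cite{Fle}, we may thus assume that $H$ is very ample and that $\Omega_X$ is semistable on every member of a general flag $X=X_d\supset\dots\supset X_1$ cut out by divisors in $|H|$. Write $\tau=\tau(H)$.

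\medskip
\emph{Step 1: A symmetric differential.} The bundles $\Sym^i\Omega_X|_{X_l}$ are semistable of degree zero, so their negative twists have no sections. The restriction sequences along the flag, ending with $H^d$ points on $X_1$, give
\[
h^0\bigl(X,\Sym^i\Omega_X(aH)\bigr)\leq\rk(\Sym^i\Omega_X)\cdot H^d\binom{a+d}{d}\qquad(a\geq0).
\]
Vanishing to order $k$ along the diagonal therefore imposes at most
\[
\binom{k-1+d}{d}H^d\binom{2m+d}{d}
\]
conditions on sections of $\cO(mH)\boxtimes\cO(mH)$. For $k=\lceil\tau m/3\rceil$, the ratio of this number to $h^0(X,mH)^2$ tends to $(2/3)^d$. For large $m$ we obtain a non-zero section $s$ whose order along the diagonal is some $j\geq\tau m/3$. Its leading term is a section
\[
0\neq Q\in H^0\bigl(X,\Sym^j\Omega_X(2mH)\bigr).
\]

\medskip
\emph{Step 2: The form $Q$ is very singular.} Put $e=\tau/(6d)$, so that $\eps(H)<e$ and $em\leq j/(2d)$. There is a family of pointed integral curves $(C_t,x_t)$ over a smooth affine variety $S$, such that $t\mapsto x_t$ is \'etale and $H\cdot C_t<e\mult_{x_t}C_t$. After shrinking $S$, the section $s$ pulls back to a section of $\mathrm{pr}_X^*\cO(mH)$ on $S\times X$. It has multiplicity $j$ along the graph of $t\mapsto x_t$. Let $\mu$ be its multiplicity along the total space of the curves.

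By the differentiation lemma (\cite[Proposition 2.3]{EKL}, \cite[Proposition 5.2.13]{Laz}), the same line bundle has a section which does not vanish identically on this total space and has multiplicity at least $j-\mu$ along the graph. Restricting it to a general $C_t$ gives $(j-\mu)\mult_{x_t}C_t\leq mH\cdot C_t$. Hence
\[
\mu\geq j-em\geq j-\frac{j}{2d}.
\]
For general $t$, the initial form of $s(x_t,\cdot)$ at $x_t$ is $Q(x_t)$. All derivatives of $s(x_t,\cdot)$ of order less than $\mu$ vanish on $C_t$. So the corresponding derivatives of $Q(x_t)$ vanish on the tangent cone of $C_t$ at $x_t$. It follows that, at the geometric generic point of $X$, the projective hypersurface $\{Q=0\}$ has a point of multiplicity at least $j-j/(2d)$.

\medskip
\emph{Step 3: The destabilizing flag.} Let $V$ be the generic fibre of $\Omega_X$, a vector space over $K=\bC(X)$. Over $\overline K$, make the point found in Step 2 a coordinate point. The corresponding variable then has exponent at most $j/(2d)<j/d$ in every monomial of $Q$. Thus $Q$ is unstable, and Theorem \ref{thm:Kempf} applies. We claim that
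\begin{equation}\label{eq:gap}
\lambda_1-\lambda_r\geq\frac{j}{2d}\geq\frac{\tau m}{6d}.
\end{equation}

The hypersurface $\{Q_0=0\}$ is a limit of projective transforms of $\{Q=0\}$. Its set of points of multiplicity at least $j-j/(2d)$ is therefore non-empty. This set is closed and invariant under the one-parameter group defining the grading, so it contains a fixed point. Hence there is a homogeneous basis of $\bigoplus G_i\otimes\overline K$ in which one variable, say in $G_{i_0}\otimes\overline K$, has exponent at most $j/(2d)$ in every monomial of $Q_0$.

Since $F(Q_0)\neq0$, some monomial of $F$ is non-zero at $Q_0$. By equivariance under the diagonal torus, $p\lambda_{i_0}$ is then a sum of $p$ such exponents. So $\lambda_r\leq\lambda_{i_0}\leq j/(2d)$. As $\lambda_1\geq j/d$, this proves \eqref{eq:gap}.

\medskip
\emph{Step 4: Conclusion.} Extend the $V_i$ to saturated subsheaves $\cW_i\subset\Omega_X$, and put $T_i=-c_1(\cW_i)$. Outside a set of codimension two they form a flag of subbundles. There $F(Q_0)$ is a non-zero regular section of
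\[
\cO(2mpH)\otimes\bigotimes\det(\cW_i/\cW_{i-1})^{\otimes p\lambda_i},
\]
and it extends to $X$. Since $c_1(\Omega_X)=0$, the class
\[
2mH-\sum_{i=1}^{r-1}(\lambda_i-\lambda_{i+1})T_i
\]
is $\bQ$-effective. Pairing with $H$ and using \eqref{eq:gap}, we find $0<i<r$ with $(T_i,H)\leq12d\,q(H)/\tau$. The class $T_i$ is non-zero by stability. It is pseudo-effective, because torsion-free quotients of the cotangent bundle of a non-uniruled projective manifold have pseudo-effective determinant \cite{CP}.
\end{proof}

\begin{corollary}\label{cor:instability}
Let $h\in\Mov$ with $q(h)=1$ and $\eps(h)<1/(17n)$. Then there is a pseudo-effective integral class $T\neq0$ with $(T,h)\leq35n$.
\end{corollary}
\begin{proof}
By Proposition \ref{prop:facts}(3), there are rational classes $H$ arbitrarily close to $h$ which are ample on some model and satisfy $H-h\in\Mov$. Since $12\sqrt2<17$, inequality \eqref{eq:tau} shows that Proposition \ref{prop:instability} applies to $H$ on that model. For $H$ close enough to $h$ it gives $(T,h)\leq(T,H)\leq34n\sqrt{q(H)}\leq35n$.
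\end{proof}

\section{Linear systems and Lagrangian fibrations}\label{sec:Lag}

In this section $\pi\colon X\to\bP^n$ is a Lagrangian fibration with class $f$, and $A$ is a very general fibre. It is an abelian variety, and every big class restricts to an ample class on it. We extend sections from the fibres for line bundles which need not be nef on $X$.

Let $K=\bC(\bP^n)$. The generic fibre $X_K$ is a torsor under an abelian variety $J$ over $K$. As usual, we identify $A$ with the geometric generic fibre by means of an isomorphism $\bC\cong\overline K$, compatibly with divisor classes from $X$.

\begin{lemma}\label{lem:simple}
The only abelian subvarieties of $J$ defined over $K$ are $0$ and $J$.
\end{lemma}
\begin{proof}
Let $B$ be another one. Pull back an ample divisor from the torsor $X_K/B$ and take its closure in $X$. The restriction to $A$ is nef, but neither ample nor numerically trivial. This is impossible, because $H^2(X,\bQ)\to H^2(A,\bQ)$ has rank one \cite[Lemma 2.2]{Mat16}.
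\end{proof}

For a big $\bQ$-divisor $D$, let $\eps_A(D)$ be the Seshadri constant of $D|_A$. Let $w_A(D)$ be the supremum of the multiplicities at points of effective $\bQ$-divisors on $A$ numerically equivalent to $D|_A$. Restricting jets and counting sections gives
\begin{equation}\label{eq:easy}
\eps(D)\leq\eps_A(D)\leq(D^n\cdot A)^{1/n}\leq w_A(D).
\end{equation}
The next lemma uses the method of \cite{Nak}.

\begin{lemma}\label{lem:width}
One has $w_A(D)\leq n\,\eps_A(D)$.
\end{lemma}
\begin{proof}
Fix $e>\eps_A(D)$ and an origin of $A$. Consider the integral curves $C\ni0$ with $D\cdot C<e\mult_0C$. The abelian subvariety which they generate is non-zero. As a group of translations it is independent of the origin, so it is Galois invariant. By Lemma \ref{lem:simple} it is all of $A$. A sum of such curves which is not $A$ is therefore enlarged by adding a suitable further one. So $A=C_1+\dots+C_l$ with $l\leq n$.

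Let $G\equiv mD|_A$ be an effective divisor with $\mult_yG\geq u$, and let $C$ be one of these curves. Let $\mu$ be the multiplicity of $G$ along $y+C$. Applying a suitable invariant differential operator of order $\mu$ to local equations of $G$ gives a non-zero section of $\cO(G)|_{y+C}$. The local expressions glue because all lower derivatives vanish on the curve. They have order at least $u-\mu$ at $y$. Hence $(u-\mu)\mult_0C\leq mD\cdot C$, and $G$ has multiplicity at least $u-me$ at every point of $y+C$.

After $l$ steps, $G$ has multiplicity at least $u-nme$ at every point of $A$. Thus $u\leq nme$.
\end{proof}

\begin{definition}
A $\bQ$-divisor $D$ on $X$ is \emph{good} if its augmented base locus $\Bp(D)$ does not dominate $\bP^n$.
\end{definition}

Goodness is preserved under positive scaling and under adding non-negative multiples of $f$. The following lemma applies the differentiation technique of \cite{ELN} to Hamiltonian vector fields.

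\begin{lemma}\label{lem:Hamilton}
Let $D$ be a big $\bQ$-divisor. Then $D+uf$ is good for every rational $u\geq2w_A(D)$.
\end{lemma}
\begin{proof}
Write $D\sim_\bQ H+E$ with $H$ ample and $E$ effective. We may assume that $A$ is not contained in $E$. Let $G=mE$ be integral, with defining section $s$, and put $k=\lfloor mw_A(D)\rfloor$. Then $s|_A$ has order at most $k$ at every point.

Local coordinates on $\bP^n$ have Hamiltonian vector fields $\xi_1,\dots,\xi_n$ on $X$. They commute, annihilate functions from the base, and span the tangent spaces of the smooth fibres. Let $\cD_k$ be the left $\cO_X$-module of differential operators on $\cO(G)$ which, in a local trivialization, has the basis $\xi^\alpha$ with $|\alpha|\leq k$. By the chain rule and the Leibniz rule it is independent of the coordinates and the trivialization. The order filtration has the quotients $\Sym^i\pi^*\Omega_{\bP^n}$ for $0\leq i\leq k$. Evaluation on $s$ is an $\cO_X$-linear map
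\[
\cD_k\longrightarrow\cO(G),
\]
and by the choice of $k$ it is surjective along $A$.

The bundle $\cE=\pi^*\Omega_{\bP^n}(2)$ is globally generated. Fix a very ample $H_1$ and put $H_0=\det\cE+(2n+1)H_1$, which does not depend on $m$. The bundle $\cO(2kf+H_0)\otimes\cD_k$ is an iterated extension of the bundles
\[
\Sym^i\cE\otimes\cO\bigl(2(k-i)f+H_0\bigr).
\]
By Griffiths vanishing \cite[Section 7.3.A]{Laz} and $K_X=0$, the bundle $\Sym^i\cE\otimes\det\cE$ has no higher cohomology after any ample twist. So these bundles are $0$-regular with respect to $H_1$. Their extension is $0$-regular too, hence globally generated. Thus $|G+2kf+H_0|$ has no base point on $A$. Finally,
\[
D+uf\sim_\bQ\Bigl(H-\frac{H_0}{m}+\Bigl(u-\frac{2k}{m}\Bigr)f\Bigr)+\frac1m(G+2kf+H_0),
\]
and the first summand is ample for large $m$. So the closed set $\Bp(D+uf)$ misses $A$.
\end{proof}

\begin{lemma}\label{lem:extend}
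Let $L$ be a line bundle and $t>0$ a rational number such that $L-tf$ is good. Let $U\subset\bP^n$ be the open set of points $b$ whose fibre $A_b$ is smooth and disjoint from $\Bp(L-tf)$.
\begin{enumerate}
\item If $t\geq2n$, then for all distinct $b_1,b_2\in U$ the map
\[
H^0(X,L)\to H^0(A_{b_1},L)\oplus H^0(A_{b_2},L)
\]
is surjective.
\item One has $\eps(L)\geq\min\{t,\eps_A(L)\}$. By homogeneity this also holds for $\bQ$-divisors $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the definition of $\Bp$ and Bertini's theorem, $L-tf\sim_\bQ H+E$, where $H$ is ample and $E$ is effective with multiplicity less than $1/2$ at every point over $U$.

Let $b_1,\dots,b_r\in U$ be distinct, and let $s\geq0$ be an integer with $r(n+s)\leq t$. Averaging many general hyperplanes through each $b_i$ gives an effective $\bQ$-divisor $\Gamma$ on $\bP^n$ of degree $r(n+s)$, with multiplicity $n+s$ at the $b_i$ and less than $1/2$ elsewhere. The multiplier ideal $\cJ$ of $E+\pi^*\Gamma$ is trivial over $U\setminus\{b_1,\dots,b_r\}$. It is contained in $I_i^{s+1}$, where $I_i$ is the ideal of $A_{b_i}$. In particular, each $A_{b_i}$ supports a connected component $Z_i$ of the scheme defined by $\cJ$.

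Since $L-E-\pi^*\Gamma$ is ample, Nadel vanishing shows that $H^0(X,L)$ surjects onto $\bigoplus H^0(Z_i,L)$. On the fibres over $U$ the bundle $L$ is ample, so it has no higher cohomology there. By base change, every section of $L/I_i^{s+1}L$ extends to a neighbourhood of $A_{b_i}$, and hence to $Z_i$. Therefore
\begin{equation}\label{eq:onto}
H^0(X,L)\longrightarrow\bigoplus_iH^0(X,L/I_i^{s+1}L)
\end{equation}
is surjective. For $r=2$ and $s=0$ this is (1).

For (2), let $0<e<\min\{t,\eps_A(L)\}$ and $s=\lfloor em\rfloor$. For large $m$ we have $n+s\leq mt$, and $mL|_A$ separates $s$-jets at a point $x\in A$. By base change and Nakayama's lemma, the sections of $mL$ defined near $A$ separate $s$-jets of $X$ at $x$. By \eqref{eq:onto}, applied to $mL$ with $r=1$, so do the global sections. Hence $\eps(L)\geq e$.
\end{proof}

\begin{proposition}\label{prop:cusp}
Let $L\in\Pos$ be a line bundle with $q(L)>0$, and put $t_0=\frac{q(L)}{2(L,f)}$. If $\eps(L)<t_0/(7n)$, then $L-\frac{t_0}{2}f$ is good and $\eps(L)=\eps_A(L)$.
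\end{proposition}
\begin{proof}
Put $w=w_A(L)$. By Lemma \ref{lem:cone} the class $L-t_0f$ is pseudo-effective, so $L-tf$ is big for all $t<t_0$. These classes have the same restriction to $A$. Lemma \ref{lem:Hamilton} therefore shows:
\begin{equation}\label{eq:good}
L+uf\text{ is good for every rational }u>2w-t_0.
\end{equation}
Apply Lemma \ref{lem:extend}(2) to $L+uf$, with rational $u\to3w$ and $t\to w$. Together with \eqref{eq:easy} and Lemma \ref{lem:width}, this yields $\eps(L+3wf)\geq\eps_A(L)\geq w/n$. From
\[
L=\frac{t_0}{t_0+3w}(L+3wf)+\frac{3w}{t_0+3w}(L-t_0f)
\]
we obtain
\[
\frac{t_0}{7n}>\eps(L)\geq\frac{t_0w}{n(t_0+3w)}.
\]
Thus $w<t_0/4$, and $L-\frac{t_0}2f$ is good by \eqref{eq:good}. Since $\eps_A(L)\leq w<t_0/2$, Lemma \ref{lem:extend}(2) gives $\eps(L)\geq\eps_A(L)$. The reverse inequality is in \eqref{eq:easy}.
\end{proof}

\section{Main Theorem}\label{sec:main}

We now give the precise statement and its first consequences.

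\begin{theorem}\label{thm:main}
For every $\rho$ there is an effectively computable constant $c=c(\rho)$ with the following property. Let $L$ be a big and nef line bundle on an irreducible symplectic variety $X$ of dimension $2n$ and Picard number $\rho$.
\begin{enumerate}
\item Either $\eps(L)\geq\sqrt{q(L)}/(cn^4)$, or $\eps(L)=\eps_A(L)$ for the very general fibre $A$ of a rational Lagrangian fibration.
\item Suppose that $q(L)>16c^2n^{10}$ and that $L$ is not birational. Then there are a rational Lagrangian fibration and a dense open set $U\subset\bP^n$ such that
\[
H^0(X,kL)\longrightarrow H^0(A_{b_1},kL)\oplus H^0(A_{b_2},kL)
\]
is surjective for all $k\geq1$ and all distinct $b_1,b_2\in U$.
\end{enumerate}
\end{theorem}

From now on put $C(\rho)=16c(\rho)^2$.

\begin{corollary}\label{cor:criterion}
Let $L$ be big and nef with $q(L)>C(\rho)n^{10}$. Then $L$ is birational if and only if its restriction to the general fibre of every rational Lagrangian fibration is birational.
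\end{corollary}
\begin{proof}
A birational map restricts birationally to the general fibre of any fibration. Conversely, suppose that $L$ is not birational, and take the fibration of Theorem \ref{thm:main}(2). Outside its base locus, $|kL|$ separates points in distinct fibres over $U$, and it restricts to the complete linear system on each of them. So its map is generically finite of a given degree exactly when this holds on the general fibre. For $k=1$ it follows that the restriction of $L$ is not birational.
\end{proof}

\begin{corollary}\label{cor:3L}
Let $L$ be big and nef with $q(L)>C(\rho)n^{10}$. Then $|2L|$ defines a generically finite map, and $kL$ is birational for all $k\geq3$.
\end{corollary}
\begin{proof}
This is clear if $L$ is birational. Otherwise the preceding proof reduces it to the general fibre. On an abelian variety, the square of an ample line bundle is base point free and all higher powers are very ample.
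\end{proof}

\begin{corollary}
Let $L$ be big and nef with $q(L)\geq c(\rho)^2n^8$. Then $\eps(L)\geq1$, as conjectured in \cite{EKL}.
\end{corollary}
\begin{proof}
Ample line bundles on abelian varieties have Seshadri constant at least one \cite{Nak}. Apply Theorem \ref{thm:main}(1).
\end{proof}

\section{Proof of the main theorem (Theorem \ref{thm:main})}\label{sec:proof}

We first combine Sections \ref{sec:walls} and \ref{sec:cotangent}.

\begin{lemma}\label{lem:small}
Let $h\in\Mov$ with $q(h)=1$. Either $\eps(h)\gtrsim n^{-3}$, or there is an integral class $0\neq M\in\Mov$ with $(M,h)\lesssim n^3$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reflect} it suffices to find $M$ in $\Pos$, since $h$ pairs non-negatively with effective divisors. Apply Proposition \ref{prop:walls} with $R=36\kappa n$. In its second case we are done, so let $h'$ be as in the first case. Then $(h,h')\lesssim n^2$, and Lemma \ref{lem:cone} gives
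\begin{equation}\label{eq:compare}
2(h,h')h-h'\in\Pos,\qquad 2(h,h')h'-h\in\Pos.
\end{equation}
If $\eps(h')\geq1/(17n)$, the first relation yields $\eps(h)\geq\eps(h')/(2(h,h'))\gtrsim n^{-3}$.

Otherwise Corollary \ref{cor:instability} provides a pseudo-effective integral class $T\neq0$ with $(T,h')\leq35n$. Let $T=P+\sum a_iD_i$ be its Zariski decomposition. By Lemma \ref{lem:denominator}, each $D_i$ would contribute at least $R/\kappa=36n$ to $(T,h')$. So there is no negative part, and $M=T$ lies in $\Mov$. The second relation in \eqref{eq:compare} gives $(M,h)\leq2(h,h')(M,h')\lesssim n^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:small} to $h=L/\sqrt{q(L)}$. There is $c_0=c_0(\rho)$ such that, with $\delta=\sqrt{q(L)}/(c_0n^3)$, either $\eps(L)\geq\delta$ or some integral class $0\neq M\in\Mov$ satisfies
\[
\frac{q(L)}{2(L,M)}\geq\delta.
\]
Set $c=7c_0$, and assume that
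\begin{equation}\label{eq:thin}
\eps(L)<\frac{\sqrt{q(L)}}{cn^4}=\frac{\delta}{7n}.
\end{equation}
Then $M$ exists, and $L-\delta M$ is pseudo-effective by Lemma \ref{lem:cone}.

If $q(M)>0$, then $M$ is big and nef on some model. Proposition \ref{prop:EKL} gives $\eps(L)\geq\delta\,\eps(M)\geq\delta/(2n)$, which contradicts \eqref{eq:thin}.

So $q(M)=0$. By Theorem \ref{thm:SYZ}, the class $M$ is a positive integer multiple of the class $f$ of a fibration $X'\to\bP^n$. Hence $t_0=q(L)/(2(L,f))\geq\delta$. By \eqref{eq:thin}, Proposition \ref{prop:cusp} applies on $X'$. It shows that $\eps(L)=\eps_A(L)$, which proves (1), and that $L-\frac{t_0}{2}f$ is good.

Under the assumptions of (2) we have $\delta/(7n)>4n$, while $\eps(L)\leq4n$ by Proposition \ref{prop:EKL}. Thus \eqref{eq:thin} holds, and the fibration just found has $t_0/2>14n^2$. In particular $L-2nf$ is good. For every $k\geq1$ we have $\Bp(kL-2nf)\subset\Bp(L-2nf)$, because $f$ is nef. Now Lemma \ref{lem:extend}(1) proves (2).
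\end{proof}

\section{Discussion of the hypotheses}\label{sec:discussion}

For a line bundle $B$ on a K3 surface $S$, let $B_n$ be the induced line bundle on $S^{[n]}$. It satisfies $q(B_n)=B^2$ and $H^0(S^{[n]},B_n)=\Sym^nH^0(S,B)$. It is big and nef if $B$ is.

\emph{A lower bound for $q(L)$ is necessary in the criterion.} Let $B$ be the polarization of a double plane of Picard number one, and put $L=2B_n$. Then $q(L)=8$, and $(L,f)$ is divisible by $4$ for all $f\in\Pic(S^{[n]})$. By \eqref{eq:K3fibre} below, $L$ is very ample on the general fibre of any rational Lagrangian fibration. But $L$ is not birational, since its map factors through $\Sym^n\bP^2$. We do not know the optimal bound, nor whether it can be chosen independently of $n$.

\emph{The multiples in Corollary \ref{cor:3L} are optimal.} Let $S$ be elliptic with fibre $E$ and section $\Sigma$, and let $B=\Sigma+mE$ with $m\geq2$. Then $q(B_n)=2m-2$ is arbitrarily large. The map of $|B_n|$ has $n$-dimensional image. The map of $|2B_n|$ factors through the symmetric power of the quotient of $S$ by the fibrewise involution.

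\emph{The role of Theorem \ref{thm:SYZ}.} In the proof of the main theorem it is used only when $q(M)=0$. So it is not needed if $\Pic(X)$ has no non-zero isotropic class. In that case every big and nef $L$ with $q(L)>C(\rho)n^{10}$ is birational. For the known deformation types the required fibrations were constructed earlier, see \cite{Mat17,MO,MR}.

\section{Birationality for K3$^{[n]}$-type and OG10-type}\label{sec:K3}

All known deformation types have $\rho\leq22$. Let $C$ be the largest of the corresponding constants $C(\rho)$.

For K3$^{[n]}$-type and OG10-type the Fujiki constant is $(2n)!/(2^nn!)$. So $L^n\cdot A=n!\,(L,f)^n$ for a smooth fibre $A$ of a rational Lagrangian fibration with class $f$. The primitive polarization $\theta$ induced on $A$ is principal \cite{Wie16,MO}. Comparing degrees gives
\begin{equation}\label{eq:K3fibre}
L|_A\equiv(L,f)\,\theta
\end{equation}
for every big and nef $L$.

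\begin{proposition}\label{prop:K3}
Let $X$ be of K3$^{[n]}$-type or of OG10-type, and let $L$ be big and nef with $q(L)>Cn^{10}$. Then $L$ is birational if and only if there is no $f\in\Pic(X)$ with $q(f)=0$ and $(L,f)\in\{1,2\}$.
\end{proposition}
\begin{proof}
On a principally polarized abelian variety, a line bundle of class $k\theta$ is birational exactly when $k\geq3$. By Corollary \ref{cor:criterion} and \eqref{eq:K3fibre}, $L$ fails to be birational exactly when the class $f$ of some rational Lagrangian fibration satisfies $(L,f)\in\{1,2\}$.

Now let $f$ be any isotropic integral class with $(L,f)>0$, so that $f\in\Pos$. By Lemma \ref{lem:reflect} and Theorem \ref{thm:SYZ}, it is the sum of an effective divisor and the class $f'$ of a rational Lagrangian fibration. As $L$ is big and nef, $0<(L,f')\leq(L,f)$. Hence it makes no difference whether the condition is tested on classes of fibrations or on all isotropic classes.
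\end{proof}

\section{Birationality for Kum$^n$-type and OG6-type}\label{sec:Kum}

For Kum$^n$-type with $n\geq2$ and for OG6-type the Fujiki constant is $(n+1)(2n)!/(2^nn!)$. The primitive polarization $\theta$ on a smooth fibre has $\chi(\theta)=n+1$ \cite{Wie18,MR}. So \eqref{eq:K3fibre} holds again. This time there is no hyperelliptic case.

\begin{proposition}\label{prop:Kum}
Let $X$ be of Kum$^n$-type with $n\geq2$ or of OG6-type, and let $L$ be big and nef with $q(L)>Cn^{10}$. Then $L$ is birational if and only if there is no $f\in\Pic(X)$ with $q(f)=0$ and $(L,f)=1$.
\end{proposition}
\begin{proof}
Arguing as for Proposition \ref{prop:K3}, we only have to show that a line bundle of class $k\theta$ on the very general fibre $A$ is birational exactly when $k\geq2$.

For $k=1$ it has $n+1$ sections, and $A$ is not birational to $\bP^n$. For $k\geq3$ it is very ample. For $k=2$ it is very ample by Ohbuchi's theorem \cite[Theorem 4.5.5]{BL}, provided that line bundles of class $\theta$ have no fixed divisor.

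Suppose that there is a fixed divisor, and let $B\subsetneq A$ be the identity component of its stabilizer. All line bundles of class $\theta$ are translates of each other, so $B$ depends only on $\theta$. It is therefore Galois invariant, and $B=0$ by Lemma \ref{lem:simple}. By the decomposition theorem \cite[Theorem 4.3.1]{BL}, the pair $(A,\theta)$ is the product of a factor without fixed divisor and a principally polarized factor, and the fixed divisor is pulled back from the latter. Since $B=0$, the first factor is trivial. So $\theta$ is principal, contrary to $\chi(\theta)=n+1$.
\end{proof}

\end{document}
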